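\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,geometry}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheoremstyle{stepstyle}{10pt}{5pt}{\em}{0pt}{\em}{:}{5pt}{}
\theoremstyle{stepstyle}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sm}{\setminus}
\newcommand{\In}{\subseteq}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\LDC}{LDC}
\DeclareMathOperator{\en}{en}
\DeclareMathOperator{\imb}{imb}

\title{Hypergraph matchings and locally decodable codes}
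\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a $D$-regular $r$-uniform hypergraph on $n$ vertices with codegrees at most~$\delta D$. The R\"odl nibble gives a matching that misses about $\delta^{1/(r-1)}n$ vertices, while in simple examples every matching misses about $\delta n$. We prove that some matching misses at most $\delta n^{1+o(1)}K$ vertices, where $K$ is the largest message length of an $(r-1)$-query locally decodable code of length~$2n$. So the optimal error term in Pippenger's theorem is $\delta n^{1+o(1)}$ for every~$r$, unless there are constant-query locally decodable codes of polynomial length. Conversely, this error term would imply superpolynomial lower bounds for locally correctable codes defined by designs.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{$r$-graph} is a hypergraph whose edges all have size~$r$. We allow repeated edges. The \emph{deficiency} $\df(\cH)$ of a hypergraph $\cH$ is the least number of vertices left uncovered by a matching. An \emph{$(n,\delta)$-regular} $r$-graph has $n$ vertices, each in the same number $D\ge1$ of edges, and any two of its vertices lie together in at most $\delta D$ edges. Up to scaling, this is a rational fractional perfect matching which gives weight at most $\delta$ to each pair.

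By Pippenger's theorem, such hypergraphs have deficiency $o(n)$ as $\delta\to0$. Many packing and design problems are of this form, and one would like to know how small the deficiency is and what prevents a perfect matching. Ehard, Glock and Joos~\cite{EGJ} showed that an almost perfect matching can be chosen to be pseudorandom, and they drew attention to the problem of finding deterministic pseudorandomness conditions for perfect matchings. We show that one pseudorandomness parameter bounds the deficiency, all the way down to~$\delta n^{1+o(1)}$, and that this parameter can only be large if the hypergraph contains an unexpectedly good error-correcting code.

We recall the known bounds in Section~\ref{sub:nibble} and introduce the codes in Section~\ref{sub:codes}. Our results are stated in Section~\ref{sub:results}.

\subsection{The error term in Pippenger's theorem}\label{sub:nibble}
The following bound was proved for linear hypergraphs by Alon, Kim and Spencer~\cite{AKS}, and in general by Vu~\cite{Vu} after work of Kostochka and R\"odl~\cite{KR}.

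\begin{theorem}[Vu]\label{thm:vu}
For $r\ge3$ there is $c$ such that every $(n,\delta)$-regular $r$-graph $\cH$ of large degree $D$ has $\df(\cH)=O(\delta^{1/(r-1)}n\log^cD)$.
\end{theorem}

For linear hypergraphs, this is the point at which a random set of uncovered vertices stops spanning many edges. Alon, Kim and Spencer asked whether their bound is tight. Kang, K\"uhn, Methuku and Osthus~\cite{KKMO} showed that it is not for $r\ge4$: under mild assumptions, augmenting the matching raises the exponent by~$\Theta(r^{-3})$. Gould and Kelly~\cite{GK} obtained larger gains when the codegrees of larger sets decay. Their bound is never below $\sqrt\delta\,n$, and for linear hypergraphs its exponent is~$1/(r-1)$. Much more is known for Latin squares and Steiner triple systems, by work of Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY} and of Montgomery~\cite{Mo}.

In the other direction, disjoint copies of a Steiner system whose order is not divisible by $r$ have deficiency $\Omega(\delta n)$. So the best exponent of $\delta$ lies between roughly $1/r$ and~$1$.

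\subsection{Locally decodable codes}\label{sub:codes}
A map $\mathcal C\colon\{0,1\}^K\to\{0,1\}^N$ is a \emph{$(q,\eta)$-locally decodable code} if for each $i\in[K]$ there is a randomized algorithm with the following property. Given any word within distance $\eta N$ of some $\mathcal C(b)$, it reads at most $q$ positions and returns $b_i$ with probability at least $1/2+\eta$. This notion is due to Katz and Trevisan~\cite{KT}. Let $\LDC_{q,\eta}(N)$ be the largest $K$ for which there is such a code of length at most~$N$.

For fixed $q\ge2$ and $\eta$, it is known that
\begin{equation}\label{eq:known}
\LDC_{q,\eta}(N)\le N^{1-2/q}(\log N)^{O(1)};
\end{equation}
see Kerenidis and de Wolf~\cite{KW} for even $q$ and \cite{AGKM,BHKL,JM} for odd~$q$. The best constructions we know of (see \cite{Ef,PSM}) have $K=N^{o(1)}$. Whether $K$ can be a power of $N$ is a central open problem in coding theory.

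\subsection{Matchings beyond the nibble}\label{sub:results}
Our first theorem says that the deficiency exceeds $\delta n$ by little more than the message length of the best code.

\begin{theorem}\label{thm:codes}
For all $r\ge2$ and $\alpha>0$ there are $\eta>0$ and $n_0$ such that every $(n,\delta)$-regular $r$-graph $\cH$ with $n\ge n_0$ satisfies
\[\df(\cH)\le\delta n^{1+\alpha}\,\LDC_{r-1,\eta}(2n).\]
\end{theorem}

Codes cannot be avoided here. Call an $r$-graph $\cG$ on $m$ vertices a \emph{$\gamma$-near-design} if its degrees are at least $\gamma m$ and its codegrees are at most~$1/\gamma$. Its \emph{code} consists of the vectors in $\mathbb F_2^{V(\cG)}$ that sum to zero on every edge. Each position of a codeword can be recovered from a random edge through it, so this code is locally correctable with $r-1$ queries. Such codes were studied for designs by Barkol, Ishai and Weinreb~\cite{BIW}, in connection with Hamada's conjecture. Their dimension is polylogarithmic for $r\le4$ by a theorem of Kothari and Manohar~\cite{KM}. For $r\ge5$ we know of no bound of the form~$m^{o(1)}$.

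\begin{prop}\label{prop:converse}
Fix $r$ and $\gamma$, and let $m$ be large. If the code of an $r$-uniform $\gamma$-near-design on $m$ vertices has dimension~$K$, then there is an $(n,O(1/n))$-regular $r$-graph $\cH$ with $n=\Theta(m^2)$ and $\df(\cH)\ge K/\log_2(m+1)$.
\end{prop}

Together, these results place the matching problem between two problems about codes.

\begin{cor}\label{cor:sandwich}
For each fixed $r\ge3$, we have {\rm(i)}$\Rightarrow${\rm(ii)}$\Rightarrow${\rm(iii)}.
\begin{enumerate}[label={\rm(\roman*)}]
\item $\LDC_{r-1,\eta}(N)\le N^{o(1)}$ for every fixed $\eta>0$.
\item Every $(n,\delta)$-regular $r$-graph has deficiency at most $\delta n^{1+o(1)}$.
\item For every fixed $\gamma>0$, the codes of $r$-uniform $\gamma$-near-designs on $m$ vertices have dimension at most~$m^{o(1)}$.
\end{enumerate}
\end{cor}

By~\eqref{eq:known}, statement (ii) holds for $r=3$. We do not prove (ii) unconditionally for $r\ge4$. For Steiner systems on $n$ points with block size~$r$, Theorem~\ref{thm:codes} and \eqref{eq:known} give deficiency at most $n^{1-2/(r-1)+o(1)}$, and any improvement of the exponent in \eqref{eq:known} will carry over.

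We derive Theorem~\ref{thm:codes} from a statement about a single hypergraph. For a vertex $v$ and $U\In V(\cH)$, let $d_v(U)$ be the proportion of the edges $e\ni v$ with $e\sm\{v\}\In U$. The vector $(d_v(U))_{v\in V(\cH)}$ is the \emph{profile} of~$U$. Let $\kappa_\eps(\cH)$ be the logarithm of the least size of a set of vectors which approximates every profile to within $\eps$ in each coordinate. This is a variant of the gradient complexity of Chatterjee and Dembo~\cite{CD}. The following is our main result.

\begin{theorem}\label{thm:main}
For all $r\ge2$ and $\alpha>0$ there are $\eps>0$ and $n_0$ such that every $(n,\delta)$-regular $r$-graph $\cH$ with $n\ge n_0$ satisfies
\[\df(\cH)\le n^{\alpha}\bigl(\delta n+\kappa_\eps(\cH)\bigr).\]
\end{theorem}

Note that $\cH$ is not assumed to expand or to contain any small configurations. After some preliminaries, we prove Theorem~\ref{thm:main} in Section~\ref{sec:proof}. Theorem~\ref{thm:codes} and Proposition~\ref{prop:converse} are proved in Section~\ref{sec:apps}.

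\section{Preliminaries}

For a vector $y$ and a set $R$ of coordinates, let $y(R):=\sum_{e\in R}y_e$. We write $y^+$ and $y^-$ for the positive and negative parts of~$y$. Inequalities between vectors are meant coordinatewise, and $\|\cdot\|$ is the $\ell^1$-norm. An event holds \emph{with very high probability} (wvhp) if it fails with probability~$n^{-\omega(1)}$. Constants in a hierarchy $a\ll b$ are chosen from right to left.

A random variable $X$ is \emph{$(b,c)$-concentrated} around $X_0$ if
\[\pr[|X-X_0|>\gamma b+u]\le2\exp\Bigl(-\frac{\gamma u}{20c}\Bigr)\qquad\text{for all }\gamma\in(0,1],\ u>0.\]
If $X_0$ is not mentioned, it is~$\ex X$. We use the inequalities of McDiarmid~\cite{McD}, Freedman~\cite{Fr} and Talagrand~\cite{Ta} in the following forms.

\begin{lemma}\label{lem:conc}\leavevmode
\begin{enumerate}[label={\rm(\roman*)}]
\item A function of independent variables, on which the $i$th variable has effect at most $c_i\le c$, is $(\sum c_i,c)$-concentrated.
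\item Suppose that a process in discrete or continuous time is a sum of jumps in $[0,c]$, and that its compensator is at most~$b$. Then its final value is $(b,c)$-concentrated around that of the compensator.
\item Let $Z$ be a uniformly random subset of a finite set, and suppose $\pr[Z\in\cB]\ge1/2$. With probability at least $1-2e^{-u^2/4}$, for every vector $c\ge0$ there is $Z'\in\cB$ with $c(Z\triangle Z')\le u\|c\|_2$.
\end{enumerate}
\end{lemma}

The \emph{hard-core matching} with fugacities $q_f$ is the random matching which equals $F$ with probability proportional to $\prod_{f\in F}q_f$. The next lemma is a Dobrushin-type estimate.

\begin{lemma}\label{lem:hc}
Let $F$ be a hard-core matching in an $r$-graph, where $\sum_{f\ni v}q_f\le\theta\le1/(2r)$ for all~$v$. Then $(1-r\theta)q_f\le\pr[f\in F]\le q_f$. If adding $f$ to a matching changes a function $g$ by at most $c_f\le c$, then $g(F)$ is $(\sum q_fc_f,c)$-concentrated.
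\end{lemma}

\begin{proof}
The first assertion follows from $\pr[f\in F]=q_f\pr[f\cap V(F)=\emptyset]$. The upper bound remains true given the status of any other edges. Let $m_f$ be the largest difference between the means of $g$ given $f\in F$ and given $f\notin F$, under any such conditioning. Given $f\in F$, the law of $F\sm\{f\}$ is that of $F$ given that all edges meeting $f$ are absent. Imposing these absences one at a time gives $m_f\le c_f+\sum_{f'\cap f\ne\emptyset}q_{f'}m_{f'}$. Hence $\max m_f\le2c$ and $\sum q_fm_f\le2\sum q_fc_f$. The edge exposure martingale has increments at most $m_f$ and conditional variances at most $q_fm_f^2$, so Freedman's inequality completes the proof.
\end{proof}

We will grow random subsets of an ordered finite set by \emph{moves}. A move adds a set $f$ of at most $r$ new elements. We denote it by~$f$, although different moves may add the same set. A \emph{current} $J$ assigns a number $J(T,f)\ge0$ to each move $f$ and each set $T$ disjoint from it, viewed as a flow from $T$ to $T\cup f$. Adding the elements of each move in increasing order turns $J$ into the current
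\[\bar J(T,v):=\sum_{f\ni v\colon T\cap f=f_{<v}}J(T\sm f,f),\qquad\text{where }f_{<v}:=\{u\in f:u<v\}.\]
Its moves add one element, and we call them \emph{single} moves. Note that $\|\bar J\|\le r\|J\|$, and that $J$ and $\bar J$ have the same net inflow at every set.

\begin{lemma}\label{lem:flow}\leavevmode
\begin{enumerate}[label={\rm(\roman*)}]
\item Let $\mu_t$ be probability distributions such that $\frac{d}{dt}\mu_t(T)$ is the net inflow of a current $J_t$ at~$T$. Suppose that the rates $J_t(T,f)/\mu_t(T)$ are bounded, with $0/0=0$. The Markov process with these rates and the correct initial law has law $\mu_t$ at each time~$t$.
\item Given a current $J$ and a current $G$ of single moves, there is a current $J'\le J$ with $\bar J'\le G$ and $\|J-J'\|\le\|(\bar J-G)^+\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds as the forward equation has a unique solution. For (ii), multiply $J(T,f)$ by the least value of $\min\{1,G/\bar J\}$ on the path from $T$ to $T\cup f$.
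\end{proof}

We call $J'$ the \emph{truncation of $J$ to~$G$}.

Finally, we need some entropy inequalities for matrices. A \emph{state} is a positive semidefinite matrix $\varrho$ of trace~$1$. Let $H(\varrho)$ be the entropy of its eigenvalues, and $H_{\cB}(\varrho)$ the entropy of its diagonal in an orthonormal basis~$\cB$.

\begin{lemma}\label{lem:quantum}
Let $\varrho=\sum_ap_a\varrho_a$ be a convex combination of $N\times N$ states.
\begin{enumerate}[label={\rm(\roman*)}]
\item $H(\varrho)\le H_{\cB}(\varrho)$ and $H(\varrho)\le H(p)+\sum_ap_aH(\varrho_a)$.
\item $0\le H_{\cB}(\varrho)-\sum_ap_aH_{\cB}(\varrho_a)\le H(\varrho)$.
\item If all inner products between $\cB$ and $\cB'$ have modulus $N^{-1/2}$, then $H_{\cB}(\varrho)+H_{\cB'}(\varrho)\ge\log N$.
\end{enumerate}
\end{lemma}

For (i) and Holevo's bound (ii), see \cite[Chapters 11 and 12]{NC}. Part (iii) is due to Maassen and Uffink~\cite{MU}.

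\section{Proof}\label{sec:proof}

We begin with an outline. We grow a random vertex set whose final law is invariant under complementation, so it suffices to cover this set almost completely. To cover a vertex that was missed earlier, we add the rest of an edge through it to the growing set. This has to be done without changing the law of the set. Suppose that this law is almost invariant under flipping single vertices. Then any two ways of growing the set which add each vertex at the same rate have almost the same current. We can therefore replace one by the other, at the cost of a few single moves, which create new uncovered vertices.

The difficulty is that we have to condition on the uncovered vertices. The set may then satisfy parity constraints, as in Proposition~\ref{prop:converse}. Theorem~\ref{thm:smooth} below shows that ignoring about $\kappa_\eps(\cH)$ vertices restores the invariance.

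\medskip
Throughout this section, let $1/n\ll\eps\ll\beta\ll\eta\ll\alpha,1/r$. The letter $C$ denotes constants that depend only on $r$ and $\alpha$ and may change from line to line. Constants in $O(\cdot)$ may depend on everything but $n$ and~$\cH$. Write $V:=V(\cH)$ and $\kappa:=\kappa_\eps(\cH)$. We may assume that $\delta n+\kappa\le n^{1-\alpha}$. Let $D$ be the degree, $x$ the edge vector with all entries $1/D$, and $A$ the vertex--edge incidence matrix. Define $W$ by $AA^{\mathsf T}/D=I+W$. Then $W$ is symmetric, its entries lie in $[0,\delta]$, and its row sums are $r-1$. In particular, $\delta n\ge1$.

For a random set $U\In V$ with law~$\mu$, define the \emph{energy} at $v$ by
\[\en_v:=1+4^{r-1}\ex\bigl[d_v(U)d_v(V\sm U)\bigr]-\frac{2^{r+1}}D\sum_{e\ni v}\ \sum_{T\In V\sm e}\sqrt{\mu(T)\mu(T\cup e)}.\]
It is small if $v$ has typical degrees and $\mu$ is almost invariant under adding an edge at~$v$.

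\begin{theorem}\label{thm:smooth}
For every random set $U\In V$ and every $Y\In V$,
\[|Y|\log2-H(U\cap Y\mid U\sm Y)\le C\kappa/\eps+C\sum_{v\in Y}(\en_v^++\eps)^{1/4}.\]
\end{theorem}

In the proof we view $\sqrt\mu$ as a quantum state and measure it outside~$Y$. Measuring part of a state to approximate the rest by a product state is an idea from mean-field theory; see Brand\~ao and Harrow~\cite{BH}.

\begin{proof}
For $\omega\in\mathbb C^V$ let $\omega^T:=\prod_{u\in T}\omega_u$ and $\Phi_v(\omega):=2^{r-1}D^{-1}\sum_{e\ni v}\omega^{e\sm\{v\}}$. Let $\Omega$ be the set of all $\omega$ that vanish on $Y$ and take values in $\{\pm1,\pm i\}$ elsewhere.

Given $\omega\in\Omega$, replace its four non-zero values by variables. By interpolation, $\Phi(\omega)$ is a fixed linear combination of the $r^4$ vectors obtained by substituting values from $\{1/r,\dots,1\}$. Each of these is $2^{r-1}$ times the mean profile of a set with independent elements. By Lemma~\ref{lem:conc}(i), this mean is within $\eps$ of an actual profile. So there is a map $\omega\mapsto a(\omega)\in\mathbb C^V$ with at most $\exp(r^4\kappa)$ values such that $|a(\omega)-\Phi(\omega)|\le C\eps$ on~$\Omega$.

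Let $\psi:=\sqrt\mu$. For $\omega\in\Omega$ define a vector, indexed by the sets $T\In Y$, by
\[\psi_\omega(T):=2^{-|V\sm Y|}\sum_{T'\In V\sm Y}\bar\omega^{T'}\psi(T\cup T').\]
By orthogonality of characters,
\begin{equation}\label{eq:rho}
\varrho:=\sum_{\omega\in\Omega}\psi_\omega\psi_\omega^*=\sum_{T'\In V\sm Y}\psi(\cdot\cup T')\,\psi(\cdot\cup T')^*
\end{equation}
is a state. Choose $\omega$ at random with probability $\|\psi_\omega\|_2^2$. For $v\in Y$ let
\[m_v:=2\|\psi_\omega\|_2^{-2}\sum_{T\In Y\sm\{v\}}\overline{\psi_\omega(T)}\,\psi_\omega(T\cup\{v\}),\]
so that $|m_v|\le1$. For disjoint $S,S'\In V\sm Y$, orthogonality also gives
\[\ex[m_v\omega^S]=2\sum_T\psi(T)\psi(T\cup S\cup\{v\}),\qquad\ex[\omega^S\bar\omega^{S'}]=\sum_T\psi(T\cup S)\psi(T\cup S'),\]
where $T$ runs over the subsets of $V$ disjoint from the sets added to it. The last sum is at most the average of $\pr[S\In U,\,S'\cap U=\emptyset]$ and $\pr[S'\In U,\,S\cap U=\emptyset]$. The proportion of pairs of edges at $v$ which share another vertex is at most $r\delta$, and the proportion of edges at $v$ which meet $Y\sm\{v\}$ is at most $(W\one_Y)_v$. Hence
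\begin{equation}\label{eq:bloch}
\ex\bigl[1-|m_v|^2+|\bar m_v-\Phi_v|^2\bigr]=\ex\bigl[1-2\operatorname{Re}(m_v\Phi_v)+|\Phi_v|^2\bigr]\le\en_v+C(W\one_Y)_v+C\delta.
\end{equation}

For a value $a$ of $a(\omega)$, let $z_v$ be a point of the unit circle nearest to~$\bar a_v$. Let $\cB_a$ be the tensor product over $v\in Y$ of the bases $(1,\pm z_v)/\sqrt2$. Choose an element of $\cB_{a(\omega)}$ with probability proportional to the squared modulus of its coefficient in~$\psi_\omega$. Given~$\omega$, its sign at $v$ is negative with probability
\[\tfrac12\bigl(1-\operatorname{Re}(\bar z_vm_v)\bigr)\le|z_v-m_v|\le1-|m_v|+2|\bar m_v-\Phi_v|+C\eps.\]
Group the first sum in \eqref{eq:rho} by the value of $a(\omega)$ to write $\varrho=\sum_ap_a\varrho_a$. An event of probability $p$ has entropy at most~$2\sqrt p$. So \eqref{eq:bloch} and subadditivity give
\[E:=\sum_ap_aH_{\cB_a}(\varrho_a)\le C\sum_{v\in Y}\bigl(\en_v^++(W\one_Y)_v+\eps\bigr)^{1/4}.\]

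The diagonal of $\varrho$ in the standard basis is the law of $U\cap Y$. By Lemma~\ref{lem:quantum}(ii) and~(iii), we have $H(U\cap Y)\ge|Y|\log2-E$. Applying (ii) to the second sum in \eqref{eq:rho}, and then~(i), we obtain
\[H(U\cap Y)-H(U\cap Y\mid U\sm Y)\le H(\varrho)\le r^4\kappa+E.\]
So the left-hand side in the theorem is at most $r^4\kappa+2E$.

By the chain rule, this left-hand side is subadditive in~$Y$. Split $Y$ at random into $\lceil1/\eps\rceil$ parts and apply the bound to each part. For the part $Y'$ containing~$v$ we have $\ex(W\one_{Y'})_v\le r\eps$. The theorem follows by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a:=\alpha/(30r)$ and
\begin{gather*}
\theta:=n^{-a},\qquad\tau_0:=n^{-4a},\qquad\rho:=n^{-5a},\\
h:=n^{3a}(\delta n+\kappa),\qquad\sigma_0:=\rho^{-2r-3}h,\qquad\ell_0:=n^{2a}\sigma_0.
\end{gather*}
It suffices to show that $\df(\cH)\le12\ell_0$. The construction has $N_0:=\lceil\log n/\log(1/\eta)\rceil$ phases of $m:=\lceil2\beta^{-1}\log(1/\eta)\rceil$ rounds each. Let $N:=mN_0$ and $\theta_1:=\theta/(2N)$.

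\begin{step}Linear constraints\end{step}

The uncovered set has to stay balanced. For instance, if $\cH$ is $r$-partite, it must meet all parts about equally. Such constraints come from the large eigenvalues of~$W$, and there are few of these, as in the rank bound of~\cite{BDWY}.

Let $s:=\lceil4/a\rceil$ and $Q:=W^s$. Let $\mathcal E$ be the span of the eigenvectors of $W$ whose eigenvalues have modulus at least~$n^{-a}$. Its dimension $k$ satisfies $1\le k\le n^{2a}\operatorname{tr}W^2\le r\delta n^{1+2a}$. On $\mathcal E^\perp$, the spectral norm of $Q$ is at most~$n^{-4}$. Moreover, $\|Qz\|\le C\|z\|$ for all~$z$.

The \emph{signature} $\zeta(U)$ of $U\In V$ lists the inner products of $\one_U$ with a fixed orthonormal basis of~$\mathcal E$, rounded to multiples of~$n^{-2}$. There are at most $n^{3k}\le e^h$ signatures, and
\begin{equation}\label{eq:sig}
\zeta(U)=\zeta(U')\quad\text{implies}\quad\|Q(\one_U-\one_{U'})\|\le1.
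\end{equation}
Let $\cR$ consist of the edge sets $\{e:g(e)>u\}$ with $g\in\mathcal E$ and $u\in\mathbb R$. By the Sauer--Shelah lemma, $|\cR|\le(n^r+1)^{k+1}\le e^h$. For an edge vector $y$ let $\|y\|_{\cR}:=\max_{R\in\cR}|y(R)|$.

\begin{claim}\label{cl:dual}
Let $\tau\le1$. Suppose that $\|y\|\le n^2$ and $|y(R)|\le\min\{\tau x(R),\ell/2\}+\sigma$ for all $R\in\cR$. Then there is $y'$ with $|y'|\le\tau x$, $\|y'\|\le\ell$ and $\|QA(y-y')\|\le C(\sigma+1)$.
\end{claim}

Indeed, for $g\in\mathcal E$ put $R_u^\pm:=\{e:\pm g(e)>u\}$. Then
\[\langle g,Ay\rangle=\int_0^\infty\bigl(y(R_u^+)-y(R_u^-)\bigr)du\le\sum_\pm\int_0^\infty\min\{\tau x(R_u^\pm),\ell/2\}\,du+2\sigma\max_e|g(e)|.\]
A greedy choice shows that the right-hand side equals $\langle g,A(y'+y'')\rangle$ for some $y',y''$ with $|y'|\le\tau x$, $\|y'\|\le\ell$ and $\|y''\|\le2\sigma$. By convex separation, some such pair satisfies $A(y-y'-y'')\in\mathcal E^\perp$. This proves the claim.

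For $L\In V$ let $x_L:=A^{\mathsf T}\one_L/D$, so that $Ax_L=\one_L+W\one_L$. We call $L$ \emph{$(\tau,\sigma)$-thin} if $W\one_L\le\tau$ and $x_L(R)\le\tau x(R)+\sigma$ for all $R\in\cR$. Subsets of thin sets are thin, and the parameters add under unions. Lemma~\ref{lem:conc}(ii) and a union bound give the following.
\begin{itemize}
\item[(T)] Let $\tau\ge\rho$. Suppose that a random set is generated by moves, and that each vertex is added with total compensator at most~$\tau$. Then wvhp the set is $(2r\tau,Ch)$-thin.
\end{itemize}
The \emph{imbalance} of $L$ is
\[\imb_{\tau,\ell}(L):=\min\bigl\{\|Q(\one_L-Ay)\|:\ |y|\le\tau x,\ \|y\|\le\ell\bigr\}.\]

\begin{step}The reference distribution\end{step}

Take a copy of each edge in each of the colours $1,\dots,2N$. Let $F$ be the hard-core matching on these copies with fugacities $\theta_1/D$, and let $F_i$ be its $i$th colour class. We view $F$ and $F_i$ as sets of edges of~$\cH$. Independently, let $Z$ be a uniformly random subset of~$V$, and let $\bar Z:=V\sm Z$. Denote this law of $(F,Z)$ by~$\pr_0$. Define
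\[x^F_e:=\frac{1/D-\pr_0[e\in F]}{\pr_0[e\cap V(F)=\emptyset]}\cdot\one_{e\cap V(F)=\emptyset}.\]
Then $0\le x^F\le2x$, and the mean of $\one_F+x^F$ is~$x$. In particular, the mean of $(Ax^F)_v$ given $v\notin V(F)$ is~$1$. For $Z'\in\{Z,\bar Z\}$ let $x^{Z'}$ be the restriction of $2^{r-1}x^F$ to the edges inside~$Z'$.

We claim that with probability at least $e^{-h}$ the following hold for all $R\in\cR$, all colours $i$ and both choices of~$Z'$.
\begin{enumerate}[label=(R\arabic*)]
\item $(Ax^F)_v=1\pm\rho$ for all $v\notin V(F)$, and $W\one_{V(F)}\le2r\theta$.
\item $|F\cap R|+x^F(R)=(1\pm\rho)x(R)\pm h/\rho^2$ and $|F_i\cap R|\le2\theta_1x(R)+60h$.
\item $x^{Z'}(R)=\frac12(1\pm\rho)x^F(R)\pm h/\rho^2$.
\item All but $h/\rho^3$ vertices $v$ are \emph{typical}: for both choices of $Z'$ we have $d_v(Z')=2^{1-r}\pm\rho$, and $(Ax^{Z'})_v=1\pm2\rho$ if $v\in Z'\sm V(F)$.
\item $\|Q(\one_{Z\sm V(F)}-\one_{\bar Z\sm V(F)})\|\le h$.
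\end{enumerate}

By Lemma~\ref{lem:hc}, (R1) and (R2) hold wvhp. For (R1) we can take $c_f\le2\sum_{u\in f}W_{uv}\le2r\delta$, working in $\cH-v$ for the first part. For (R2) we can take $c_f\le\one_{f\in R}+2x_f(R)$ in the first part, and the indicator of $R$ in colour $i$ in the second. Fix such an~$F$. By Lemma~\ref{lem:conc}(i), (R3) fails with probability at most~$e^{-3h}$.

In (R4) we consider four families of functions $g_v(Z)$, where $u\ne v$ has effect at most $CW_{uv}$ on~$g_v$. For each family, the event $\cB$ that every $g_v$ is within $\rho/2$ of its mean holds wvhp. Let $S$ be the set of all $v$ for which $g_v(Z)$ is not within $\rho$ of its mean, and let $c:=W\one_S$. Then $c(Z\triangle Z')\ge\rho|S|/C$ for all $Z'\in\cB$, whereas $\|c\|_2\le r\sqrt{|S|}$. So by Lemma~\ref{lem:conc}(iii), (R4) fails with probability at most~$e^{-3h}$.

For (R5) we use Beck's partial colouring argument~\cite{Be}. To sample $Z$ outside $V(F)$, repeatedly take independent uniform subsets $Z_1,Z_2$ of the undecided vertices, and put $Z_1\sm Z_2$ into $Z$ and $Z_2\sm Z_1$ into~$\bar Z$. Their signatures agree with probability at least~$n^{-3k}$. While at least $30k\log n$ vertices are undecided, the probability that fewer than a quarter of them get decided is at most $n^{-3k}/2$. By~\eqref{eq:sig}, the norm in (R5) is thus at most $Ck\log n\le h$ with probability at least $(n^{-3k}/2)^{4\log n}\ge4e^{-h}$. This proves the claim.

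Let $\pr_1$ be $\pr_0$ conditioned on (R1)--(R5), so that $\pr_1\le e^h\pr_0$. Let $\nu_i$ be the law under $\pr_1$ of
\[U_i:=(Z\sm V(F))\cup V(F_1)\cup\dots\cup V(F_i).\]
Exchanging $Z$ with $\bar Z$ and reversing the colours preserves~$\pr_1$. Hence $\nu_N$ is invariant under complementation.

An \emph{$(i,\tau,\sigma)$-stage} is a random tuple $(U,M,L,\ell)$ with the following properties. The set $U$ has law~$\nu_i$, and $M$ is a matching inside~$U$. The set $L\In U\sm V(M)$ is $(\tau,\sigma)$-thin, and $\ell\ge\max\{|L|,\ell_0\}$ is an integer. Finally,
\[\ex|U\sm(V(M)\cup L)|\le\sigma\qquad\text{and}\qquad\ex\imb_{\tau,\ell}(L)\le\sigma.\]
When constructing a stage we may ignore events of probability $n^{-\omega(1)}$, since on them we can set $L=\emptyset$.

\begin{step}A first matching\end{step}

We construct a $(0,\tau_0,\sigma_0)$-stage with $\ell=n$, by a form of the nibble. Sample $(F,Z)$ from $\pr_1$ and fix it. Let $w$ be the restriction of $(1-2\rho)x^Z$ to the edges consisting of typical vertices. Then $Aw\le1$. Call $v\in U_0$ \emph{full} if $(Aw)_v\ge1-5\rho$. All but $Ch/\rho^4$ vertices of $U_0$ are full.

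For $t\in[\rho,1-\rho]$ let $\pi_t$ be the law of a subset of $U_0$ that contains each vertex independently with probability~$t$. Its derivative is the net inflow of $G(T,v):=\pi_t(T)/(1-t)$. Let $I(T,e):=(1-\rho)w_e(1-t)^{-r}\pi_t(T)$. Then
\[\frac{\bar I(T,v)}{G(T,v)}=(1-\rho)\sum_{e\ni v}w_e\,\frac{\one_{T\cap(e\sm\{v\})=e_{<v}}}{t^{|e_{<v}|}(1-t)^{r-1-|e_{<v}|}}.\]
Under $\pi_t$, the sum has mean $(Aw)_v$ and is $(\rho^{-r},\rho^{-r}\delta)$-concentrated, so wvhp it is $(Aw)_v\pm\rho$. Hence the truncation $I'$ of $I$ to $G$ satisfies $\|I-I'\|=n^{-\omega(1)}$.

Run the process with current $I'+(G-\bar I')$, starting from~$\pi_\rho$. By Lemma~\ref{lem:flow}, its law at time $t$ is~$\pi_t$. Let $M$ be the matching formed by the moves of~$I'$, and let $L$ be the set of full vertices not covered by~$M$. Each vertex of $L$ is in the initial set, or outside the final set, or added by a single move. Apart from a current of total mass $n^{-\omega(1)}$, single moves at a full vertex have rate at most $8\rho/(1-t)$. By~(T), wvhp $L$ is $(\tau_0,\sigma_0)$-thin.

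For $R\in\cR$, the rate at which $I$ adds edges of $R$ is at most $\rho^{-r}w(R)$. At each time, it is $(r\rho^{-r}w(R),\rho^{-r})$-concentrated around $(1-\rho)w(R)$. Use this and Lemma~\ref{lem:conc}(ii) with $\gamma=\rho^{r+1}$. After integrating over time, we find that wvhp
\[|M\cap R|=(1\pm C\rho)w(R)\pm\rho^{-2r-2}h\qquad\text{for all }R\in\cR.\]
By (R2) and (R3), the vector $y:=\frac12(x-\one_F)-\one_M$ then satisfies $|y(R)|\le C\rho x(R)+C\rho\sigma_0$. By (R5) we have $\|Q(\one_{U_0\sm V(M)}-Ay)\|\le h$. Claim~\ref{cl:dual} now gives $\imb_{\tau_0,n}(L)\le\sigma_0$, as required.

\begin{step}One round\end{step}

The next claim covers a small proportion of a thin set $S$ of uncovered vertices.

\begin{claim}\label{cl:round}
Let $i\in[N]$ and $\tau_0\le\tau\le n^{-3a}$. Let $U$ have law $\nu_{i-1}$, let $M$ be a random matching inside~$U$, and put $X:=U\sm V(M)$. Suppose that a random variable $\xi$ determines
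\begin{itemize}
\item an integer $\ell\ge\ell_0$, each value of which arises from at most $n^{2\ell}$ values of~$\xi$;
\item a $(\tau,\sigma)$-thin set $S\In X$ with $|S|\le\ell$;
\item an edge vector $y$ with $|y|\le\tau x$ and $\|y\|\le\ell$.
\end{itemize}
Then, using further randomness, we can define a set $U'$ with law $\nu_i$, a matching $M'$ inside $U'$ with uncovered set $X':=U'\sm V(M')$, sets $S'\In S\cap X'$ and $L'\In V$, and an edge vector $z$ with $\|z\|\le n$, such that the following hold.
\begin{enumerate}[label={\rm(\alph*)}]
\item Given all earlier choices, $S'$ contains each vertex of $S$ independently with probability~$e^{-\beta}$.
\item $\ex|X'\sm(X\cup L')|=O(h)$ and $\ex\|Q(\one_{X'}-\one_X-Az)\|=O(h)$.
\item Wvhp $L'$ is $(C\beta\tau,Ch)$-thin and $|z(R)|\le C\beta(\tau x(R)+\sigma)+Ch$ for all $R\in\cR$.
\item Each of $|L'|$, $|X'\cap(S\sm S')|$ and $\|z-\beta(y-x_S)\|_{\cR}$ has mean at most $C\Delta$, where $\Delta:=\beta^2\ex\ell+\ex\|W\one_S-Ay\|$.
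\end{enumerate}
\end{claim}

The rest of this step proves the claim. Sample $(F,Z)$ afresh from $\pr_1$ conditioned on $U_{i-1}=U$. Put $\lambda_e:=\beta Dy_e^+/\theta_1\le\beta\tau/\theta_1\le n^{-3a/2}$. Give each $e\in F_i$ an independent time~$t_e$, which is $0$ with probability $1/2$, uniform in $(0,1]$ with probability~$\lambda_e$, and $\infty$ otherwise. For $t\in[0,1]$ let $U(t)$ be the union of $U$ and all $e\in F_i$ with $t_e\le t$. Let $\zeta:=\zeta(U(0))$.

For a value $\xi_0$ of~$\xi$, the \emph{ideal model} samples $(F,Z)$ from $\pr_0$ and the times using the numbers $\lambda_e$ given by~$\xi_0$. The actual law, restricted to the event $\xi=\xi_0$, is at most $e^h$ times the ideal one. A union bound therefore gives the following.
\begin{itemize}
\item[(U)] Suppose that for each $\xi_0$ we are given an event with probability at most $n^{-4\ell}$ in its ideal model. Then wvhp the event belonging to $\xi$ does not occur.
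\end{itemize}

\medskip\noindent\emph{The edges of $F_i$ are hard to locate.}
Fix~$t$. Let $q_e:=2^{r-1}\theta_1/D$ if $e$ lies inside $U(t)$ or inside its complement, and $q_e:=0$ otherwise. Let $p_e$ be the conditional probability of $e\in F_i$, either given $(U(t),\xi)$ or given $(U(t),\xi,\zeta)$. In both cases, $\Gamma_e:=(|p_e-q_e|-\eps q_e)^+$ satisfies
\begin{equation}\label{eq:post}
\ex\sum_e\Gamma_e\le\log^2n\cdot\ex\ell.
\end{equation}
To see this, condition on $U(t)$ in an ideal model. Then $F$ is again a hard-core matching. Its fugacities are at most $2^r\theta_1/D$, and those of colour $i$ are $(1\pm2\lambda_e)q_e$. The set $R:=\{e:p_e>(1+\eps)q_e\}$ is determined by $U(t)$, $\xi$ and one of at most $e^h$ signatures. So by Lemma~\ref{lem:hc} and~(U), wvhp $|F_i\cap R|-(1+\eps)q(R)\le C\eps^{-1}\ell\log n$. The mean of the left-hand side is $\ex\sum_{e\in R}\Gamma_e$. The edges with $p_e<(1-\eps)q_e$ are treated in the same way.

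\medskip\noindent\emph{Choosing the vertices to ignore.}
Let $\mu$ be the law of $U(t)$ given~$\xi$. For $T\In V\sm e$, changing the time of $e$ shows that
\[\frac{\pr[U(t)=T,\ e\in F_i\mid\xi]}{1/2-t\lambda_e}=\frac{\pr[U(t)=T\cup e,\ e\in F_i\mid\xi]}{1/2+t\lambda_e}.\]
Since $p_e=(1\pm\eps)q_e\pm\Gamma_e$, we deduce that
\[\frac1D\sum_{e\ni v}\ \sum_{T\In V\sm e}|\mu(T)-\mu(T\cup e)|\le C\eps+\frac C{\theta_1}\sum_{e\ni v}\ex[\Gamma_e\mid\xi].\]
We have $U(t)\triangle Z\In V(F)$. So if $v$ is typical, (R1) shows that $d_v(U(t))$ and $d_v(V\sm U(t))$ are both $2^{1-r}\pm C\theta$. Using $2\sqrt{bc}\ge b+c-|b-c|$, we see that the energy of $\mu$ satisfies
\[\en_v\le C\eps+\frac C{\theta_1}\sum_{e\ni v}\ex[\Gamma_e\mid\xi]+C\,\pr[v\text{ is not typical}\mid\xi].\]
By \eqref{eq:post} and (R4), there is a set $B$ determined by $\xi$ such that $\ex|B|\le n^{2a}\ex\ell$ and $\int_0^1\en_v^+dt\le C\eps$ for all $v\notin B$.

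For a fixed value of $\xi$ and $Y\In V\sm B$, let
\[\varphi(Y):=|Y|\log2-\int_0^1H\bigl(U(t)\cap Y\mid U(t)\sm Y,\ \zeta\bigr)dt.\]
Conditioning on $\zeta$ lowers an entropy by at most~$h$. So Theorem~\ref{thm:smooth} gives $\varphi(Y)\le O(h)+C_1\eps^{1/4}|Y|$, where $C_1$ depends only on $r$ and~$\alpha$. Choose $Y=Y(\xi)$ to maximize $\varphi(Y)-2C_1\eps^{1/4}|Y|$. Comparison with the empty set shows that $|Y|=O(h)$. For $v\notin B\cup Y$, comparison with $Y\cup\{v\}$ shows that
\[\int_0^1\Bigl(\log2-H\bigl(\one_{v\in U(t)}\mid U(t)\sm(Y\cup\{v\}),\ \zeta\bigr)\Bigr)dt\le2C_1\eps^{1/4}.\]
From now on, let $\mu_t$ be the law of $U(t)\sm Y$ given $(\xi,\zeta)$, and let $\partial_v:=\sum_T|\mu_t(T)-\mu_t(T\triangle\{v\})|$. By Pinsker's inequality,
\begin{equation}\label{eq:flip}
\ex\Bigl[\int_0^1\partial_v\,dt\Bigm|\xi\Bigr]\le C\eps^{1/8}\qquad\text{for all }v\notin B\cup Y.
\end{equation}

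\medskip\noindent\emph{Two systems of moves.}
The first system consists of the edges $e$ with weights $\beta y_e^+$. The second consists of the edges $e$ with weights $\beta y_e^-$, together with a \emph{link move} $e\sm\{v\}$ of weight $\beta/D$ for each $v\in S$ and $e\ni v$. We say that this link move is \emph{at}~$v$, and that it belongs to an edge set $R$ if $e$ does. In both systems, discard the moves that meet~$Y$.

Let $w\in\{w^1,w^2\}$ denote the weights of either system, and let $w(v)$ be the weight of the moves that add~$v$. Then $w(v)\le2\beta\tau$, the total weight is at most~$2\ell$, and the moves that add any two given vertices have weight at most~$C\delta$. Moreover,
\begin{equation}\label{eq:loads}
\sum_v|w^1(v)-w^2(v)|\le\|W\one_S-Ay\|+C|Y|.
\end{equation}
Put $\chi_f(T):=2^{|f|}\one_{T\cap f=\emptyset}-1$ and
\begin{align*}
g(T):={}&\sum_v\Bigl|\sum_{f\ni v}w_f\bigl(2^{|f|-1}\one_{T\cap(f\sm\{v\})=f_{<v}}-1\bigr)\Bigr|\\
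&+\sum_{v\in S}\Bigl|\sum_{f\text{ at }v}w_f\chi_f(T)\Bigr|+\max_{R\in\cR}\Bigl|\sum_{f\in R}w_f\chi_f(T)\Bigr|.
\end{align*}
For a uniformly random~$T$, the three terms have means at most $C\sqrt{\delta n\ell}$, $C\sqrt\delta\,\ell$ and $C\sqrt{h\ell}$. Here we use variances for the first two and Lemma~\ref{lem:conc}(i) for the third. A vertex $u$ has effect at most $Cw(u)$ on~$g$, so $g(U(t))\le g(Z)+C\sum_{u\in V(F)}w(u)$. In an ideal model, both terms on the right have mean $o(\ell)$ and are $(C\ell,C\tau)$-concentrated. As $\tau\le n^{-3a}$, it follows from (U) that
\begin{equation}\label{eq:g}
\ex\,g(U(t))=o(\ex\ell).
\end{equation}

For $j\in\{1,2\}$ define currents on the subsets of $V\sm Y$ by
\[I^j(T,f):=2^{|f|}w^j_f\,\mu_t(T),\qquad G^j(T,v):=2w^j(v)\,\mu_t(T).\]
For two currents we write $J\approx J'$ if $\ex\int_0^1\|J-J'\|dt\le C\Delta$. Replacing $\mu_t(T\sm f)$ by $\mu_t(T)$ in the sum defining $\bar I^j(T,v)$ shows that
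\[\|\bar I^j-G^j\|\le C\sum_vw^j(v)\partial_v+2\sum_T\mu_t(T)g(T).\]
The vertices of $B$ contribute at most $C\tau|B|$, which has mean $o(\ex\ell)$. So \eqref{eq:flip}--\eqref{eq:g} give
\begin{equation}\label{eq:close}
\bar I^1\approx G^1\approx G^2\approx\bar I^2.
\end{equation}

\medskip\noindent\emph{Exchanging the moves.}
The derivative of $\mu_t$ is the net inflow of the current
\[J(T,e):=\frac{\lambda_e}{1/2-t\lambda_e}\,\pr[U(t)\sm Y=T,\ e\in F_i,\ t_e>t\mid\xi,\zeta],\]
in which the move $e$ adds $e\sm Y$. Let $J^0$ be its restriction to the edges avoiding~$Y$. Since $2\lambda_e\cdot2^{r-1}\theta_1/D=2^r\beta y_e^+$, it follows from \eqref{eq:post} and $\lambda_e\le n^{-3a/2}$ that $J^0\approx I^1$.

Let $J'$ be the truncation of $J^0$ to~$G^1$. In $I^2$, scale down the link moves at each $v\in S$ wherever necessary to make their total rate at most~$\beta$. The loss is bounded by the second term of~$g$. Let $I'$ be the truncation of the result to~$\bar J'$. By \eqref{eq:g}, \eqref{eq:close} and Lemma~\ref{lem:flow}(ii),
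\begin{equation}\label{eq:trunc}
J'\approx J^0,\qquad I'\approx I^2,\qquad\bar I'\approx\bar J'.
\end{equation}

Starting from $U(0)\sm Y$, run the Markov process with current
\[(J-J')+I'+(\bar J'-\bar I').\]
Its rates are bounded and its net inflow is that of~$J$. So, given $(\xi,\zeta)$, its law at time $t$ is~$\mu_t$. We implement the link moves at $v\in S$ by thinning an independent Poisson clock of rate~$\beta$. Let $S'$ consist of the vertices whose clocks never ring. Call a link move \emph{repeated} if it is not made at the first ring of its clock. The mean number of repeated moves is at most $\beta^2\ex\ell$.

Let $L'$ be the set of vertices added by single moves or repeated moves. Let $M_1$ be the matching formed by the edges of all moves of $J^0-J'$ and $I'$ which are not repeated. Here a link move $e\sm\{v\}$ contributes the edge~$e$.

Finally, resample $F$, $Z$ and the times from their conditional law given $\xi$, $\zeta$ and the event that $U(1)\sm Y$ is the final set of the process. We mark the new sample with hats. Its joint law with $\xi$ is the same as that of the original sample. Thus $U':=\hat U_i$ has law~$\nu_i$, and $S\In\hat U_{i-1}$. Let $M'$ consist of the edges of
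\[M,\qquad\{e\in F_i:t_e=0\},\qquad M_1,\qquad\{e\in\hat F_i:\hat t_e=\infty\}\]
that avoid~$Y$. This is a matching inside $U'$ which does not cover any vertex of~$S'$. Let $M_2:=\{e\in\hat F_i:0<\hat t_e\le1\}$ and $z:=\one_{M_2}-\one_{M_1}$.

\medskip\noindent\emph{Verifying the claim.}
Part (a) holds by construction. Every vertex of $X'\sm(X\cup L')$ lies in~$Y$, in one of the at most $4|Y|$ edges omitted from~$M'$, or in a move of $J-J^0$. The mean number of these moves is at most~$\ex|Y|$. Moreover, up to an error of norm $C|Y|$,
\[\one_{X'}-\one_X=\one_{\hat U(0)}-\one_{U(0)}+Az.\]
The sets $\hat U(0)$ and $U(0)$ have the same signature, so (b) follows from~\eqref{eq:sig}.

Single moves and link moves add each vertex at rate at most $C\beta\tau$. So (T) gives the first part of~(c). By (R2), we always have $\lambda(F_i\cap R)\le2\beta\tau x(R)+h$. This bounds the conditional mean of $|M_2\cap R|$ and, up to a factor~$3$, the rate at which $J$ adds edges of~$R$. The corresponding rate for $I'$ is at most $2^r\beta(y^-+x_S)(R)\le C\beta(\tau x(R)+\sigma)$. The second part of (c) now follows from Lemma~\ref{lem:conc}(ii).

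We turn to~(d). The bound on $|L'|$ follows from~\eqref{eq:trunc}. By \eqref{eq:g} and~\eqref{eq:trunc}, the mean number of rings at which no move is made is at most~$C\Delta$. This gives the bound on $|X'\cap(S\sm S')|$.

By Lemma~\ref{lem:conc}(ii), wvhp the number of moves of $I'$ in each $R\in\cR$ is within $C\sqrt{h\ell}$ of its compensator. The rate of $I^2$ on $R$ at a set $T$ is $w^2(R)\pm g(T)$. As the process has law $\mu_t$, \eqref{eq:g} and \eqref{eq:trunc} give
\[\ex\|\one_{M_1}-\beta(y^-+x_S)\|_{\cR}\le C\Delta.\]
In an ideal model, $\lambda(F_i\cap R)$ has mean $(1\pm r\theta)\beta y^+(R)$ and is $(\ell,n^{-3a/2})$-concentrated, by Lemma~\ref{lem:hc}. So by~(U), wvhp it is $\beta y^+(R)\pm o(\ell)$ for all $R\in\cR$. Given $F_i$ and~$\xi$, the times are independent. Hence $\ex\|\one_{M_2}-\beta y^+\|_{\cR}=o(\ex\ell)$. This proves (d) and Claim~\ref{cl:round}.

\begin{step}Iteration\end{step}

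Let $(U,M,L,\ell)$ be an $(i,\tau,\sigma)$-stage, where $i\le N-m$ and $1\le\tau/\tau_0=\sigma/\sigma_0\le n^{a/2}$. We construct an $(i+m,\Lambda\tau,\Lambda\sigma)$-stage $(U^*,M^*,L^*,\ell^*)$ with
\begin{equation}\label{eq:phase}
\Lambda=C\log(1/\eta)\qquad\text{and}\qquad\ex\ell^*\le\eta\,\ex\ell+2\ell_0.
\end{equation}

Choose $y_0$ attaining $\imb_{\tau,\ell}(L)$, as a function of $(L,\ell)$. Put
\[u:=W(\one_L-Ay_0),\qquad y:=\frac1DA^{\mathsf T}\Bigl(Ay_0+\sum_{j=0}^{s-1}(-W)^ju\Bigr)-y_0.\]
As $L$ is thin, we have $|u|\le C\tau$. Hence $|y|\le C\tau x$, and clearly $\|y\|\le C\ell$. Since $AA^{\mathsf T}/D=I+W$, we have $W\one_L-Ay=(-W)^su$. Therefore
\begin{equation}\label{eq:solve}
\ex\|W\one_L-Ay\|\le C\,\ex\imb_{\tau,\ell}(L)\le C\sigma.
\end{equation}

Let $p:=e^{-\beta}$ and $S_0:=L$. For $j=0,\dots,m-1$ in turn, apply Claim~\ref{cl:round} in colour $i+j+1$, with $S_j$, $p^jy$, $C\tau$ and $\lceil C\rceil\ell$ in place of $S$, $y$, $\tau$ and~$\ell$, and with $\xi=(\ell,L,S_j)$. Write $S_{j+1}$, $X_{j+1}$, $L_j$ and $z_j$ for the resulting $S'$, $X'$, $L'$ and~$z$. Let $U^*$ and $M^*$ be the final set and matching.

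By~(a), $S_j$ contains each vertex of $L$ independently with probability~$p^j$. So
\[\ex\|W(\one_{S_j}-p^j\one_L)\|\le\ex\sqrt{r\delta n\ell},\qquad\ex\|x_{S_j}-p^jx_L\|_{\cR}\le C\,\ex\sqrt{h\ell}.\]
Both bounds are $o(\ex\ell)$, and so is~$\sigma$. By~\eqref{eq:solve}, we thus have $\Delta\le C\beta^2\ex\ell$ in every round. Define
\[L^*:=X_m\cap\Bigl(S_m\cup\bigcup_jL_j\cup\bigcup_j\bigl(X_{j+1}\cap(S_j\sm S_{j+1})\bigr)\Bigr),\qquad y^*:=\sum_jz_j-(y-x_L).\]
A vertex of $X_m\sm L^*$ either lies in $U\sm(V(M)\cup L)$ or is counted in the first part of (b) in some round. Hence $\ex|X_m\sm L^*|\le2\sigma$. Recall that $\one_L=Ax_L-W\one_L$. Summing the second part of (b) over all rounds and using \eqref{eq:solve}, we obtain
\begin{equation}\label{eq:newimb}
\ex\|Q(\one_{L^*}-Ay^*)\|\le C\sigma.
\end{equation}

We have $\beta m\le3\log(1/\eta)$. So by~(c), wvhp $L^*$ is $(\Lambda\tau,\Lambda\sigma)$-thin and
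\[|y^*(R)|\le C\log(1/\eta)\,(\tau x(R)+\sigma)\qquad\text{for all }R\in\cR.\]
Next, note that $p^m\le\eta^2$, that $\sum_{j<m}\beta p^j=1\pm2\eta^2$, and that
\[y^*=\sum_j\bigl(z_j-\beta(p^jy-x_{S_j})\bigr)+\sum_j\beta(p^jx_L-x_{S_j})+\Bigl(\sum_j\beta p^j-1\Bigr)(y-x_L).\]
Since $m\beta^2\le\eta^2$, part (d) shows that $|L^*|$ and $\|y^*\|_{\cR}$ have means at most $C\eta^2\ex\ell$. Let $\ell^*:=\lceil\ell_0+|L^*|+2\|y^*\|_{\cR}\rceil$. Then Claim~\ref{cl:dual} and \eqref{eq:newimb} give $\ex\imb_{\Lambda\tau,\ell^*}(L^*)\le\Lambda\sigma$, provided that the constant in $\Lambda$ is large enough. This proves~\eqref{eq:phase}.

As $\eta\ll\alpha,1/r$, we have $\Lambda^{N_0}\le n^{a/2}$. So we can start from the stage of Step~3 and carry out $N_0$ such phases. At the end, $U$ has law $\nu_N$ and $\ex\ell\le\eta^{N_0}n+4\ell_0\le5\ell_0$. Hence $\ex\df(\cH[U])\le6\ell_0$. The set $V\sm U$ has the same law as~$U$, so
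\[\df(\cH)\le\ex\bigl[\df(\cH[U])+\df(\cH[V\sm U])\bigr]\le12\ell_0.\qedhere\]
\end{proof}

\section{Applications}\label{sec:apps}

We now prove the two results that relate matchings to codes.

\subsection{From profiles to codes}
Theorem~\ref{thm:codes} follows from Theorem~\ref{thm:main}, applied with $\alpha/2$, and the next lemma. The passage from a shattered set to a code is due to Bri\"et, Dvir and Gopi~\cite{BDG}. We add a grouping step because $\cH$ may be sparse.

\begin{lemma}
Let $1/n\ll\eps,1/r$ and $\eta:=\eps/(40r)$. Every $(n,\delta)$-regular $r$-graph $\cH$ satisfies
\[\kappa_\eps(\cH)\le\delta n\,\LDC_{r-1,\eta}(2n)\log^5n.\]
\end{lemma}

\begin{proof}
Call $S\In V(\cH)$ \emph{shattered} if there are thresholds $s_v\in[0,1]$ with the following property. For every $S'\In S$ there is a set $U$ such that $d_v(U)\ge s_v+\eps/4$ for all $v\in S'$ and $d_v(U)\le s_v-\eps/4$ for all $v\in S\sm S'$. Let $S$ be a largest shattered set. Alon, Ben-David, Cesa-Bianchi and Haussler~\cite{ABCH} proved that any subset of $[0,1]^n$ which shatters no more than $d$ coordinates in this sense has an $\eps$-net in the maximum norm of size $\exp(O((d+1)\log^2(n/\eps)))$. Thus $\kappa_\eps(\cH)=O((|S|+1)\log^2n)$.

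Let $g:=\lceil\delta n\log^2n\rceil$ and $K:=\lfloor|S|/g\rfloor$. It suffices to construct a code with message length~$K$, and we may assume $K\ge1$. Choose disjoint random $g$-sets $S_1,\dots,S_K\In S$. By Chernoff's bound for sampling without replacement, there is an outcome in which
\[\frac{(W\one_{S_i})_u}g\le p_u:=\frac{2(W\one_S)_u}{|S|}+\frac1n\qquad\text{for all }i\text{ and }u.\]
Note that $\sum_up_u\le2r$. To encode $b\in\{0,1\}^K$, take the set $U$ belonging to $S'=\bigcup_{i\colon b_i=1}S_i$, and write down $\lceil np_u/(2r)\rceil$ copies of the bit $\one_{u\in U}$ for each vertex~$u$. The length is at most~$2n$.

To decode $b_i$, choose $v\in S_i$ and an edge $e\ni v$ uniformly at random. Read a random copy of the bit of each $u\in e\sm\{v\}$, and let $P$ be the product of these bits. Return $1$ with probability $(1+P-s_v)/2$. On an uncorrupted codeword, this is correct with probability at least $1/2+\eps/8$. Each position is read with probability at most $2r/n$. So corrupting at most $2\eta n$ positions leaves a success probability of at least $1/2+\eps/8-4r\eta\ge1/2+\eta$.
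\end{proof}

\subsection{From codes to obstructions}
The converse is a divisibility barrier of large dimension.

\begin{proof}[Proof of Proposition~\ref{prop:converse}]
Let $\cG$ be the near-design, with vertex set~$[m]$. Let $a_1,\dots,a_m\in\mathbb F_2^K$ be the columns of a generator matrix of its code. They span $\mathbb F_2^K$ and sum to zero on each edge. At most $(m+1)^t$ vectors are sums of $t$ or fewer columns. So there is a vector $b$ which is not a sum of fewer than $K/\log_2(m+1)$ columns.

Choose disjoint sets $V_j$ with $|V_j|\in\{\deg_{\cG}(j),\deg_{\cG}(j)+1\}$ such that $\sum_j|V_j|a_j=b$, and label the vertices of $V_j$ by~$a_j$. Add a set $V_0$ of $m^2$ vertices with label~$0$. We define a fractional perfect matching as follows.
\begin{itemize}
\item For each edge $e$ of $\cG$, spread weight $1$ evenly over the $r$-sets with one vertex in each $V_j$, $j\in e$.
\item For each $j$ with $|V_j|=\deg_{\cG}(j)+1$, spread weight $1/2$ evenly over the $r$-sets with two vertices in $V_j$ and the others in~$V_0$.
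\item Complete the weight at the vertices of $V_0$ by giving equal weights to all $r$-subsets of~$V_0$.
\end{itemize}
The degrees of $\cG$ are $\Theta(m)$ and its codegrees are bounded. So there are $n=\Theta(m^2)$ vertices, and each pair has weight $O(1/n)$. Clearing denominators gives an $(n,O(1/n))$-regular $r$-graph~$\cH$. The labels sum to zero on each edge of~$\cH$. Hence the labels of the vertices missed by any matching sum to~$b$, and there are at least $K/\log_2(m+1)$ such vertices.
\end{proof}

\end{document}
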